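\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ep}{\varepsilon}
\newcommand{\pat}{\partial_t}
\newcommand{\pay}{\partial_y}
\newcommand{\pax}{\partial_x}
\newcommand{\Div}{{\rm div}_x}
\newcommand{\Grad}{\nabla_x}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ou}{\overline{u}}
\newcommand{\ov}{\overline{v}}
\newcommand{\oF}{\overline{F}}
\newcommand{\oO}{\overline{\Omega}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\loc}{{\rm loc}}
\newcommand{\supp}{{\rm supp}\,}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\title{Sharp flexibility and rigidity of continuous finite energy solutions to the Prandtl equations}
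\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\textbf{Abstract:} We consider the unsteady Prandtl equations and the hydrostatic Navier--Stokes equations in two and three space dimensions. We prove that every smooth tangential velocity compatible with the boundary conditions is a uniform limit of tangential velocities of finite energy weak solutions. For these solutions the tangential velocity $u$ is continuous, all its normal derivatives lie in every $L^q$ with $q<\infty$, and the normal velocity $v$ is locally integrable. In two dimensions both exponents are optimal: if $\pay u$ is bounded, or if $v\in L^r$ for some $r>1$, such a solution is renormalized and the approximation property fails. We also show that two--dimensional solutions with $u\in L^\infty$ and $v\in L^2$ are stable under weak convergence, so the three--dimensional theorem of Luo and Xin has no planar counterpart. Finally, apart from the fluid at rest, every initial datum of finite energy gives rise to infinitely many global solutions satisfying the energy inequality. No smoothness, monotonicity or smallness of the datum is needed.

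\section{Introduction}

Let $m\in\{1,2\}$, let $I$ be an open interval and put $\Omega=\T^m\times I$. This paper deals with the system
\begin{equation}\label{eq:sys}
\begin{split}
\pat u+\Div(u\otimes u)+\pay(vu)-\pay^2u+\Grad p&=0,\\
\Div u+\pay v&=0
\end{split}
\end{equation}
in $(0,\infty)\times\Omega$, together with the conditions
\begin{equation}\label{eq:bc}
(u,v)=0\ \text{ on }\partial\Omega,\qquad u(0,\cdot)=u_0 .
\end{equation}
Here $x\in\T^m$ and $y\in I$ are the tangential and the normal variable, $u(t,x,y)\in\R^m$ and $v(t,x,y)\in\R$ are the corresponding components of the velocity, and the pressure $p=p(t,x)$ does not depend on $y$. We treat two cases at once.
\begin{itemize}
\item[(P)] {\em The Prandtl equations.} Here $I=(0,\infty)$ and $u\to U$ as $y\to\infty$. The outer flow $U\in C^\infty([0,\infty)\times\T^m;\R^m)$ and the pressure are given and satisfy $\pat U+U\cdot\Grad U+\Grad p=0$.
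\item[(H)] {\em The hydrostatic Navier--Stokes equations.} Here $I=(0,1)$, the pressure is an unknown periodic function, and we set $U=0$. The boundary conditions for $v$ impose the constraint
\begin{equation}\label{eq:constr}
\Div\int_0^1u\dd y=0 .
\end{equation}
\end{itemize}
The first case describes a viscous boundary layer, the second a flow in a thin channel. In both of them the energy controls $u-U$ and $\pay u$, but not $v$, which contains a tangential derivative of $u$. For this reason Leray's compactness argument is not available.

The classical theory compensates for the lost derivative by assumptions on the data. For $m=1$ and data monotone in $y$, the problem (P) is locally well posed, see Oleinik and Samokhin \cite{OS} and also \cite{AWXY}, \cite{MW}. If in addition the pressure is favourable, global weak solutions were found by Xin and Zhang \cite{XZ}; see \cite{JLY} for uniqueness and regularity in the monotone class, and \cite{ZW} for a local theory allowing degenerate critical points. Without structural assumptions there is a local theory for analytic and Gevrey data \cite{SC}, \cite{DGV}. On the other hand, smooth solutions may blow up \cite{EE}, and the linearization at a non--monotone shear flow is ill posed in Sobolev spaces \cite{GVD} and may have no weak solution at all \cite{DAK}. The picture for (H) is similar, see \cite{Re}, \cite{GMV}, \cite{PZZ}.

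Convex integration, brought to fluid mechanics by De Lellis and Sz\'ekelyhidi \cite{DLSz1}, \cite{DLSz2}, was applied to the inviscid version of \eqref{eq:sys} in \cite{ChMi} and \cite{BMT2}. The two results closest to ours concern the viscous system. Luo and Xin \cite[Theorem 1]{LX} considered (P) with $m=2$. They proved that if a classical solution is perturbed by a smooth, compactly supported, divergence--free field whose tangential part has zero mean in $x$, then the result is a weak-$*$ limit in $L^\infty$ of H\"older continuous weak solutions. Their theorem gives no $L^2$ bound on $\pay u$. They also remark that the construction does not seem to extend to $m=1$, and that the intermittent building blocks of \cite{BV}, \cite{MoSz} do not seem to apply directly. Boutros, Markfelder and Titi \cite{BMT1} then obtained non--uniqueness for $m=1$ with a generalized notion of weak solution.

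These works leave two questions. Does the two--dimensional system have an approximation property of this kind, and at which regularity is it lost? Do solutions of Leray--Hopf type exist for general data of finite energy, and are they unique? The three theorems below address both.

Finite energy solutions and admissible solutions (those satisfying the energy inequality) are defined in Section \ref{s:def}. They are ordinary distributional solutions, and all the products in \eqref{eq:sys} are locally integrable functions. By a {\em profile} we mean any $\ou\in C^\infty([0,\infty)\times\oO;\R^m)$ which vanishes on $\partial\Omega$ and has the following property: in case (P) the difference $\ou-U$ and all its derivatives decay faster than any power of $y$, locally uniformly in $t$, and in case (H) the constraint \eqref{eq:constr} holds. A profile need not satisfy any evolution equation. For $N\in\mathbb N$ we write
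\[
\|h\|_{(N)}=\sup_{t\geq0}\ \max_{0\leq j\leq N}\ \sup_{1\leq q\leq N}\|\pay^jh(t)\|_{L^q(\Omega)} .
\]

\begin{theorem}\label{t:flex}
Consider {\rm (P)} or {\rm (H)} with $m\in\{1,2\}$. For every profile $\ou$, every $\ep>0$ and every $N\geq2$ there is a finite energy solution $(u,v)$ with $u(0)=\ou(0)$ such that
\begin{equation}\label{eq:class}
u\in C([0,\infty)\times\oO),\qquad \pay^j(u-U)\in C([0,\infty);L^q(\Omega))\quad\text{for all }j\geq0,\ 1\leq q<\infty,
\end{equation}
and
\begin{equation}\label{eq:close}
\|u-\ou\|_{L^\infty}+\|u-\ou\|_{(N)}\leq\ep .
\end{equation}
\end{theorem}

\begin{theorem}\label{t:rigid}
Let $m=1$ and let $\pax p$ be locally bounded. Let $u\in L^\infty_\loc$ and $v\in L^1_\loc$ solve \eqref{eq:sys} in the sense of distributions in an open subset of $\R^3$.
\begin{itemize}
\item[(i)] If $v\in L^2_\loc$, then $\pay u\in L^2_\loc$. Moreover, if $(u_k,v_k)$ are solutions with the same pressure, $u_k$ converges weakly-$*$ in $L^\infty_\loc$ and $v_k$ converges weakly in $L^2_\loc$, then $u_k$ converges strongly in $L^2_\loc$ and the limit is a solution.
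\item[(ii)] If $\pay u\in L^q_\loc$ and $v\in L^r_\loc$ with $2\leq q\leq\infty$ and $\frac1q+\frac1r\leq1$, then the solution is renormalized, that is, for every $\eta\in C^2(\R)$
\begin{equation}\label{eq:renorm}
\pat\eta(u)+\pax(u\eta(u))+\pay(v\eta(u))-\pay^2\eta(u)+\eta'(u)\pax p=-\eta''(u)|\pay u|^2 .
\end{equation}
\end{itemize}
\end{theorem}

It follows that for $m=1$ Theorem \ref{t:flex} cannot be improved, either to $\pay u\in L^\infty_\loc$ or to $v\in L^r_\loc$ with $r>1$, and that the theorem of Luo and Xin is false in two space dimensions. The last theorem concerns the Cauchy problem in the energy space.

\begin{theorem}\label{t:cauchy}
Consider {\rm (P)} or {\rm (H)} with $m\in\{1,2\}$. Let $u_0-U(0)\in L^1(\Omega)\cap L^2(\Omega)$, and in case {\rm (H)} let $u_0$ satisfy \eqref{eq:constr}. Assume that $u_0$ and $U$ do not both vanish identically. Then \eqref{eq:sys}, \eqref{eq:bc} has infinitely many global admissible solutions. They can be chosen so that $u$ is continuous on $(0,\infty)\times\oO$ and $\pay^j(u-U)(t)\in L^q(\Omega)$ for all $t>0$, $j\geq0$ and $1\leq q<\infty$.
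\end{theorem}

Section \ref{s:def} fixes the notion of solution. In Section \ref{s:subs} we define subsolutions and state the two results on which the constructions rest. Theorems \ref{t:flex}, \ref{t:rigid} and \ref{t:cauchy} are proved in Sections \ref{s:flex}, \ref{s:rigid} and \ref{s:cauchy}. Section \ref{s:sharp} contains the optimality statements and says what remains open.

\section{Finite energy solutions}\label{s:def}

We begin with the energy balance. Put $b=\Grad(p+\frac12|U|^2)$, so that $U\cdot\pat U=-U\cdot b$. A smooth solution of \eqref{eq:sys} satisfies
\[
(\pat+u\cdot\Grad+v\pay)\frac{|u|^2-|U|^2}{2}+b\cdot(u-U)=u\cdot\pay^2u .
\]
If $u-U$ decays rapidly, integration over $\Omega$ shows that the quantity
\begin{equation}\label{eq:H}
\cH[u](t)=\int_\Omega\frac{|u|^2-|U|^2}{2}(t)\dd x\dd y+\int_0^t\!\!\int_\Omega\big(|\pay u|^2+b\cdot(u-U)\big)\dd x\dd y\dd t'
\end{equation}
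is constant in time. In case (H) the term containing $b$ vanishes by \eqref{eq:constr}, and we omit it. The natural space for $u-U$ in \eqref{eq:H} is $X=L^1(\Omega)\cap L^2(\Omega)$.

In all our constructions the pressure is a fixed smooth function. In case (H) it can be any smooth periodic function, for instance $p=0$. We abbreviate
\[
\cN(u,v)=\pat u+\Div(u\otimes u)+\pay(vu)-\pay^2u+\Grad p .
\]

\begin{definition}[Finite energy solution]\label{d:sol}
A pair $(u,v)$ is a {\em finite energy solution} if
\begin{itemize}
\item[(i)] $u-U\in C([0,\infty);X)$, $\pay u\in L^2((0,T)\times\Omega)$ for all $T>0$, and $u$ has zero trace on $\partial\Omega$;
\item[(ii)] $v$ and $vu$ belong to $L^1_\loc([0,\infty)\times\oO)$, and
\[
\int_0^\infty\!\!\int_\Omega(u\cdot\Grad\varphi+v\,\pay\varphi)\dd x\dd y\dd t=0\qquad\text{for all }\varphi\in C_c^\infty((0,\infty)\times\oO);
\]
\item[(iii)] $\cN(u,v)=0$ in the sense of distributions in $(0,\infty)\times\Omega$.
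\end{itemize}
\end{definition}

Condition (ii) contains both the incompressibility and the boundary condition for $v$. By (i), the initial datum is attained strongly.

\begin{definition}[Admissible solution]\label{d:adm}
A finite energy solution is {\em admissible} if $\cH[u]$ is non--increasing on $[0,\infty)$.
\end{definition}

In case (H) this is the Leray--Hopf inequality
\[
\tfrac12\|u(t)\|_{L^2}^2+\int_{s}^t\|\pay u\|^2_{L^2}\dd t'\leq\tfrac12\|u(s)\|_{L^2}^2 ,
\]
required for all $0\leq s\leq t$.

\section{Subsolutions}\label{s:subs}

As in \cite{DLSz1}, \cite{DLSz2}, we reduce the construction of solutions to finding one solution of a relaxed problem. For \eqref{eq:sys} it is enough to relax the flux of momentum in the normal direction.

\begin{definition}[Subsolution]\label{d:subs}
Let $J\subset(0,\infty)$ be open. A triple $(u,v,F)$, with $F$ taking values in $\R^m$, is a {\em subsolution with active set} $J$ if
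\begin{itemize}
\item[(i)] $(u,v)$ satisfies conditions (i) and (ii) of Definition \ref{d:sol}, $u$ is continuous on $(0,\infty)\times\oO$, and $u,v$ are smooth in $J\times\Omega$;
\item[(ii)] $(1+|u|)F\in L^1_\loc([0,\infty)\times\oO)$, and $F(t,\cdot)=0$ for almost every $t\notin J$;
\item[(iii)] $\cN(u,v)=\pay F$ in the sense of distributions in $(0,\infty)\times\Omega$.
\end{itemize}
\end{definition}

\begin{definition}[Admissible subsolution]\label{d:admsubs}
A subsolution is {\em admissible} if $\cH[u]$ is non--increasing on $[0,\infty)$ and has a continuous, strictly negative derivative on $J$.
\end{definition}

\begin{proposition}\label{p:subs}
Let $(\ou,\ov,\oF)$ be a subsolution with active set $J$, let $\ep>0$ and $N\geq2$. Then there is a finite energy solution $(u,v)$ satisfying \eqref{eq:close} such that $u-\ou$ is the limit of a sequence in $C_c^\infty(J\times\Omega)$, uniformly and in each of the norms $\|\cdot\|_{(k)}$. If the subsolution is admissible, the solution can be chosen admissible.
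\end{proposition}

The proposition is obtained by repeated use of the next lemma. In its statement $K$ is an absolute constant, and cubes are taken in the variables $(t,x,y)$ and are small enough for $x$ to be regarded as a point of $\R^m$. We call a sequence of functions on a cube $Q$ {\em negligible} if it has the form $\pay r_n'+r_n''$, where $r_n',r_n''\in C_c^\infty(Q)$ tend to zero in $L^1(Q)$.

\begin{lemma}\label{l:block}
Let $Q$ be an open cube and let $u,v$ be smooth on $\overline Q$ with $\Div u+\pay v=0$. Let $c,e\in\R^m$ with $|e|=1$, let $\mu,M>0$, and let $f\in C_c^\infty(Q)$ with $0\leq f\leq1$. Then there are $\phi_n\in C_c^\infty(Q)$ such that $\alpha_n=\pay\phi_n$ and $\beta_n=-e\cdot\Grad\phi_n$ have the following properties.
\begin{itemize}
\item[(a)] $\|\alpha_n\|_{L^\infty}\leq KM$ for large $n$, and $\|\alpha_n\|_{(N)}\to0$ for every $N$.
\item[(b)] $\|\beta_n\|_{L^1(Q)}\leq3\mu|Q|/M$ for large $n$.
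\item[(c)] Up to a negligible sequence,
\[
\cN(u+\alpha_ne,v+\beta_n)-\cN(u,v)=e\,\pay\Big(\mu f^2-\big(e\cdot(u-c)\big)\beta_n\Big).
\]
\item[(d)] $\displaystyle\frac{\rm d}{{\rm d}t}\int\Big(\alpha_n\,e\cdot u+\frac12\alpha_n^2\Big)\dd x\dd y\to0$ uniformly in $t$.
\end{itemize}
\end{lemma}

The perturbation consists of thin parallel jets which are almost normal to the wall. They are Mikado flows in the sense of Daneri and Sz\'ekelyhidi \cite{DaSz}, concentrated as in \cite{MoSz}. Since the jets are steep, they carry the flux $\mu f^2$ with a small tangential velocity. We confine them to strips which occupy an exponentially small part of the tangential domain, and this makes all normal derivatives small in $L^q$. The flux is then concentrated in the strips as well. To spread it out, we let the strips travel quickly through the fluid, while the jets themselves stay at rest relative to it, and we add a temporal corrector. Correctors of this kind go back to Buckmaster and Vicol \cite{BV}, see also \cite{MoSa}, \cite{ChLu}.

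\section{Proof of Theorem \ref{t:flex}}\label{s:flex}

Given a profile $\ou$, set
\begin{equation}\label{eq:vF}
\ov=-\int_0^y\Div\ou\dd y',\qquad\oF=\int_0^y\cN(\ou,\ov)\dd y' .
\end{equation}
This is a subsolution with active set $(0,\infty)$, and Proposition \ref{p:subs} gives all the assertions of Theorem \ref{t:flex}. It therefore remains to prove the lemma and the proposition.

\begin{proof}[Proof of Lemma \ref{l:block}]
We drop the index $n$. Constants denoted by $C$ or hidden in $O(\cdot)$ do not depend on $n$ and $t$. Put
\[
s=e\cdot(x-ct),\qquad\xi=s-nt,\qquad\partial_e=e\cdot\Grad,\qquad D_t=\pat+c\cdot\Grad .
\]
Then $D_ts=0$, $D_t\xi=-n$ and $\partial_es=\partial_e\xi=1$.

\medskip
{\em Step 1: the construction.} Fix $\gamma\in C_c^\infty(0,1)$ with $\int_0^1(\gamma')^2=1$ and put $K=1+\|\gamma'\|^2_{L^\infty}$. Let $w$ and $\Gamma$ be the $\frac1n$--periodic functions given on $[0,\frac1n]$ by
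\[
w(z)=\gamma'(n2^nz),\qquad\Gamma(z)=Mn^{-4}\gamma(n^4z).
\]
Denote by $\av{\cdot}$ the mean over a period. Since $\|\gamma\|_{L^\infty}\leq\int_0^1|\gamma'|\leq1$, we have
\begin{align}
\av{w^2}&=2^{-n},&\av{|w|}&\leq2^{-n},&\av{|w'|}&\leq Cn,\label{eq:w}\\
\av{(\Gamma')^2}&=M^2n^{-3},&\av{|\Gamma'|}&\leq Mn^{-3},&\av{|\Gamma|}&\leq Mn^{-7}.\label{eq:Gamma}
\end{align}
The functions $g=2^nw^2$ and $P=M^{-2}n^3(\Gamma')^2$ are non--negative and have mean one. Hence the primitives $G$ of $g-1$ and $\Pi$ of $P-1$ which vanish at zero are periodic, and $|G|,|\Pi|\leq\frac1n$.

We choose the slope
\[
\Sigma=\mu M^{-2}n^32^n .
\]
From now on $w,g,G$ are evaluated at $\xi$, while $\Gamma,P,\Pi$ are evaluated at $y-\Sigma s$. Note that
\begin{equation}\label{eq:key}
\Sigma\,w^2(\Gamma')^2=\mu\,gP .
\end{equation}
With $A=fw$ we define
\[
\phi=\phi_1+\phi_2,\qquad\phi_1=A\Gamma,\qquad\phi_2=\frac\mu nf^2G ,
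\]
and we write $\alpha_i=\pay\phi_i$ and $\beta_i=-\partial_e\phi_i$ for $i=1,2$.

All integral estimates rest on one observation. The integral of a non--negative $\frac1n$--periodic function $h$ over an interval of length $l$ is at most $(l+\frac1n)\av h$. Let $Q_t$ be a time slice of $Q$. Integrating first in $y$ and then along lines parallel to $e$, we find for large $n$ and any two such functions
\begin{equation}\label{eq:prod}
\int_{Q_t}h_1(\xi)\,h_2(y-\Sigma s)\dd x\dd y\leq2|Q_t|\av{h_1}\av{h_2}.
\end{equation}
In the rest of this proof $\|\cdot\|_1$ stands for $\sup_t\|\cdot\|_{L^1(Q_t)}$.

\medskip
{\em Step 2: proof of (a) and (b).} The operator $L=\partial_e+\Sigma\pay$ annihilates functions of $y-\Sigma s$. Therefore
\begin{equation}\label{eq:ab}
\alpha_1=A\Gamma'+(\pay A)\Gamma,\qquad\beta_1=\Sigma\alpha_1-(LA)\Gamma .
\end{equation}
Let $\rho=|w'|+(1+\Sigma)|w|$. By \eqref{eq:w} we have $\av\rho\leq Cn^3$, so \eqref{eq:Gamma} and \eqref{eq:prod} give
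\begin{equation}\label{eq:rho}
\Sigma|A|+\Sigma|\pay A|+|LA|+|L\pay A|\leq C\rho,\qquad\|\rho\,\Gamma\|_1=O(n^{-4}).
\end{equation}
For the corrector we have, for each $j\geq0$,
\begin{equation}\label{eq:corr}
\|\pay^j\alpha_2\|_{L^\infty}=O(n^{-2}),\qquad\|\pay^j\beta_2\|_1=O(n^{-1}).
\end{equation}

Now $|\alpha_1|\leq M\|\gamma'\|_{L^\infty}^2+O(n^{-4})$. Moreover $|\pay^j\alpha_1|\leq C_jn^{4j}|w|$, so the norm of $\pay^j\alpha_1$ in $L^q(Q_t)$ is $O(n^{4j}2^{-n/q})$. Together with \eqref{eq:corr} this proves (a). Next, $|\beta_1|\leq\Sigma|w||\Gamma'|+C\rho|\Gamma|$, and by \eqref{eq:prod} the integral of the first term over $Q$ is at most
\[
2|Q|\,\Sigma\,2^{-n}Mn^{-3}=2\mu|Q|/M .
\]
Together with \eqref{eq:rho} and \eqref{eq:corr} this proves (b).

\medskip
{\em Step 3: the time derivative and the proof of (d).} The operator $D_t$ does not act on $\Gamma$, and $|D_tA|+|D_t\pay A|\leq C(|w|+n|w'|)$. The last function has mean $O(n^2)$. Hence
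\begin{equation}\label{eq:Dt}
\|D_t\alpha_1\|_1=O(n^{-1}),\qquad D_t\alpha_2=\mu(1-g)\,\pay f^2+O(n^{-2}),
\end{equation}
the second relation being pointwise. Since $\alpha$ is bounded and $\|\alpha\|_1\to0$, the expression in (d) equals
\[
\int\big(\alpha\,e\cdot D_tu+(e\cdot u+\alpha)D_t\alpha\big)\dd x\dd y=\mu\int(e\cdot u+\alpha)(1-g)\,\pay f^2\dd x\dd y+o(1).
\]
The part containing $e\cdot u$ is $O(n^{-1})$, as we see by writing $1-g=-\partial_eG$ and integrating by parts. The part containing $\alpha$ is $O(n^{-2})$, because $g$ does not depend on $y$, $\|g\|_1\leq C$ and $\int|\alpha|\dd y=O(n^{-2})$ uniformly in $(t,x)$. This proves (d).

\medskip
{\em Step 4: the quadratic term.} We write $\simeq$ for equality up to a negligible sequence. Since $\partial_e\alpha+\pay\beta=0$, we have
\[
\cQ(\phi):=\alpha\,\partial_e\alpha+\beta\,\pay\alpha=\partial_e(\alpha^2)+\pay(\alpha\beta)=\beta\,\pay\alpha-\alpha\,\pay\beta .
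\]
We claim that
\begin{equation}\label{eq:Q}
\cQ(\phi)\simeq\mu\,g\,\pay f^2 .
\end{equation}
The last form of $\cQ$ gives
\[
\cQ(\phi)-\cQ(\phi_1)=\cQ(\phi_2)+\pay(\alpha_1\beta_2-\alpha_2\beta_1)+2\beta_1\pay\alpha_2-2\alpha_1\pay\beta_2 .
\]
The right--hand side is negligible by \eqref{eq:corr}, since $\|\alpha_1\|_{L^\infty}$ and $\|\beta_1\|_1$ are bounded. From \eqref{eq:ab} we obtain
\begin{align*}
\cQ(\phi_1)&=L(\alpha_1^2)-\pay\big(\alpha_1(LA)\Gamma\big)\\
&=L(A^2)(\Gamma')^2+2\Gamma\big((\pay A)(LA)\Gamma'+\alpha_1L\pay A\big)-\pay\big(\alpha_1(LA)\Gamma\big).
\end{align*}
The last two terms are negligible by \eqref{eq:rho}. By \eqref{eq:key}, the first one equals
\[
\partial_e(A^2)(\Gamma')^2+\mu\,gP\,\pay f^2 ,
\]
and $\|\partial_e(A^2)(\Gamma')^2\|_1=O(n\cdot n^{-3})$. Finally,
\[
g(P-1)\,\pay f^2=\pay\big(g\,\Pi\,\pay f^2\big)-g\,\Pi\,\pay^2f^2\simeq0,
\]
because $\|g\Pi\|_1=O(n^{-1})$. This proves \eqref{eq:Q}.

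\medskip
{\em Step 5: proof of (c).} Both velocity fields are smooth and divergence--free, so
\begin{multline}\label{eq:expand}
\cN(u+\alpha e,v+\beta)-\cN(u,v)\\
=e\big(D_t\alpha+\cQ(\phi)+(u-c)\cdot\Grad\alpha+v\,\pay\alpha-\pay^2\alpha\big)+\alpha\,\partial_eu+\beta\,\pay u .
\end{multline}
By \eqref{eq:Dt} and \eqref{eq:Q} we have $D_t\alpha+\cQ(\phi)\simeq\mu\,\pay f^2$. The terms $v\,\pay\alpha$, $\pay^2\alpha$ and $\alpha\,\partial_eu$ tend to zero in $L^1$ by (a). For every fixed smooth function $h$, \eqref{eq:ab}--\eqref{eq:corr} give
\begin{equation}\label{eq:hbeta}
h\beta=\pay(h\,\Sigma A\Gamma)-(\pay h)\,\Sigma A\Gamma-h\,(LA)\Gamma+h\beta_2\simeq0 .
\end{equation}
In particular $\beta\,\pay u\simeq0$. For the remaining term write $u-c=ae+a^\perp$ with $a=e\cdot(u-c)$. Then
\[
(u-c)\cdot\Grad\alpha=-\pay(a\beta)+(\pay a)\beta+a^\perp\cdot\Grad\alpha .
\]
The second term is negligible by \eqref{eq:hbeta}. In the third one the derivative is orthogonal to $e$ and falls only on $f$, so this term is bounded by $C(|w|+n^{-2})$ and tends to zero in $L^1$. Inserting all this into \eqref{eq:expand} yields (c).
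\end{proof}

\begin{proof}[Proof of Proposition \ref{p:subs}]
Choose a positive continuous function $\omega_0$ on $[0,\infty)\times\oO$ which decays so fast that $\omega=(1+|\ou|)\omega_0$ satisfies
\[
\|\oF\|_\omega:=\int_0^\infty\!\!\int_\Omega\omega|\oF|\dd x\dd y\dd t<\infty .
\]
The weight $\omega$ is continuous on $(0,\infty)\times\oO$ and stays fixed throughout the proof.

\medskip
{\em Step 1: one correction.} Let $(u,v,F)$ be a subsolution with active set $J$ and $\|F\|_\omega<\infty$. Let $M,\ep'>0$ and $N'\geq2$. We claim that there is a subsolution $(u',v',F')$ with the same active set such that $u'-u\in C_c^\infty(J\times\Omega)$ and
\begin{equation}\label{eq:step}
\|u'-u\|_{L^\infty}\leq KM,\quad\|u'-u\|_{(N')}\leq\ep',\quad\|v'-v\|_\omega\leq\frac3M\|F\|_\omega+\ep',\quad\|F'\|_\omega\leq\ep' ,
\end{equation}
and which is admissible if $(u,v,F)$ is.

Let $\delta>0$ and take $F_*\in C_c(J\times\Omega;\R^m)$ with $\|F-F_*\|_\omega\leq\delta$. Take a fine grid and let $Q_1,\dots,Q_l$ be those of its open cubes at whose centres $F_*$ does not vanish. Their closures lie in $J\times\Omega$. Denote the values of $F_*$ and $u$ at the centre of $Q_i$ by $-\mu_ie_i$ and $c_i$, where $\mu_i>0$ and $|e_i|=1$. If the grid is fine enough and the functions $f_i\in C_c^\infty(Q_i;[0,1])$ are close enough to one in $L^1(Q_i)$, uniform continuity gives
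\begin{equation}\label{eq:grid}
\Big\|F+\sum_i\mu_if_i^2e_i\Big\|_\omega\leq2\delta,\qquad\sum_i\mu_i|Q_i|\sup_{Q_i}\omega\leq\|F\|_\omega+2\delta,\qquad|u-c_i|\leq\delta\ \text{ in }Q_i .
\end{equation}
Apply Lemma \ref{l:block} in each cube, denote the resulting functions by $\alpha_n^i,\beta_n^i$, and let $\pay r_n'+r_n''$ be the sum of the negligible terms in (c). Set
\begin{gather*}
u'=u+\sum_i\alpha^i_ne_i,\qquad v'=v+\sum_i\beta^i_n,\\
F'=F+\sum_i\Big(\mu_if_i^2-\big(e_i\cdot(u-c_i)\big)\beta_n^i\Big)e_i+r_n'-\int_y^{\sup I}r_n''\dd y' .
\end{gather*}
The cubes are disjoint, so this is a subsolution with active set $J$. The last two terms of $F'$ tend to zero in $L^1$ and are supported in a fixed compact subset of $J\times\oO$, on which $\omega$ is bounded. By (b) and \eqref{eq:grid} we thus have, for large $n$,
\[
\|v'-v\|_\omega\leq\frac3M\big(\|F\|_\omega+2\delta\big),\qquad\|F'\|_\omega\leq3\delta+\delta\,\|v'-v\|_\omega .
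\]
Choosing first $\delta$ small and then $n$ large, and using (a), we get \eqref{eq:step}.

The difference $\cH[u']-\cH[u]$ is continuously differentiable, and its derivative is supported in a compact subset of $J$ which does not depend on $n$. By (a) and (d) this derivative tends to zero uniformly. Hence admissibility is preserved for large $n$.

\medskip
{\em Step 2: the iteration.} Start from $(u^0,v^0,F^0)=(\ou,\ov,\oF)$. For $k\geq1$ define $(u^k,v^k,F^k)$ by applying Step 1 to the previous triple with
\[
M=2^{-k-1}\ep/K,\qquad\ep'=4^{-k}\ep,\qquad N'=N+k .
\]
Then $u^k-\ou$ converges uniformly and in every norm $\|\cdot\|_{(j)}$. Its limit $u-\ou$ satisfies \eqref{eq:close}, and $u$ satisfies condition (i) of Definition \ref{d:sol}. For $k\geq2$ we have
\[
\|v^k-v^{k-1}\|_\omega\leq3K\,2^{k+1}4^{1-k}+4^{-k}\ep,
\]
which is summable. So $v^k-\ov$ converges in the norm $\|\cdot\|_\omega$ to a function $v-\ov$. Because $\omega$ contains the factor $1+|\ou|$, it follows that $v^k\to v$ and $v^ku^k\to vu$ in $L^1_\loc([0,\infty)\times\oO)$. In the same space $u^k\otimes u^k\to u\otimes u$ and $F^k\to0$. Thus $(u,v)$ is a finite energy solution. Finally $\cH[u^k](t)\to\cH[u](t)$ for every $t$, so $\cH[u]$ is non--increasing if all the $\cH[u^k]$ are.
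\end{proof}

\section{Proof of Theorem \ref{t:rigid}}\label{s:rigid}

We use commutator estimates in the tradition of \cite{DPL} and \cite{CET}. What is special about $m=1$ is that averaging in $y$ alone also regularizes $u$ in $x$. For small $\ell>0$ put
\[
h^\ell(t,x,y)=\frac1\ell\int_0^\ell h(t,x,y+z)\dd z,\qquad\delta_zh(t,x,y)=h(t,x,y+z)-h(t,x,y).
\]
The incompressibility condition gives
\begin{equation}\label{eq:der}
\pay u^\ell=\frac{\delta_\ell u}{\ell}\in L^\infty_\loc,\qquad\pax u^\ell=-\pay v^\ell=-\frac{\delta_\ell v}{\ell}\in L^1_\loc .
\end{equation}
Define $R=(u^2)^\ell-(u^\ell)^2$ and $S=(uv)^\ell-u^\ell v^\ell$. Since $R$ is a variance and $u$ is locally bounded, we have locally
\begin{equation}\label{eq:RS}
0\leq R\leq\frac1\ell\int_0^\ell|\delta_zu|^2\dd z\leq\frac C\ell\int_0^\ell|\delta_zu|\dd z,\qquad|S|\leq C\,(|v|)^\ell .
\end{equation}

The averaged momentum equation reads
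\begin{equation}\label{eq:aver}
\pat u^\ell+\pax(u^2)^\ell+\pay(uv)^\ell-\pay^2u^\ell+\pax p=0 .
\end{equation}
It may be tested with $\zeta\eta'(u^\ell)$, where $\zeta$ is smooth with compact support. To see this, mollify \eqref{eq:aver}, test with $\zeta\eta'$ evaluated at the mollification of $u^\ell$, integrate by parts, and remove the mollification. By \eqref{eq:der}, each of the resulting products has one factor converging in $L^1$, while the other factors converge boundedly almost everywhere. Using $\pax u^\ell+\pay v^\ell=0$, we arrive at
\begin{multline}\label{eq:ident}
\int\zeta\,\eta''(u^\ell)|\pay u^\ell|^2=\int\Big(\eta(u^\ell)\big(\pat\zeta+u^\ell\pax\zeta+v^\ell\pay\zeta+\pay^2\zeta\big)-\zeta\,\eta'(u^\ell)\,\pax p\Big)\\
+\int\Big(R\,\pax\big(\zeta\eta'(u^\ell)\big)+S\,\pay\big(\zeta\eta'(u^\ell)\big)\Big).
\end{multline}
Here and below, integrals and norms are taken in $(t,x,y)$ over a fixed neighbourhood of $\supp\zeta$.

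\medskip
{\em Proof of (i).} Take $\eta(u)=u^2/2$ and $\zeta=\chi^2$ with $0\leq\chi\leq1$, and put
\[
\Theta(\ell)=\sup_{0<z\leq\ell}\|\chi\,\delta_zu\|_{L^2}<\infty .
\]
By \eqref{eq:der} and \eqref{eq:RS} we have $\|\pax u^\ell\|_{L^2}\leq C/\ell$, $\|\chi R\|_{L^2}\leq C\Theta(\ell)$ and $\|S\|_{L^2}\leq C$. Thus \eqref{eq:ident} implies
\[
\|\chi\,\pay u^\ell\|_{L^2}^2\leq C+C\,\frac{\Theta(\ell)}\ell+C\,\|\chi\,\pay u^\ell\|_{L^2}.
\]
We absorb the last term and multiply by $\ell^2$ to get $\|\chi\,\delta_\ell u\|_{L^2}^2\leq C\ell^2+C\ell\,\Theta(\ell)$. The right--hand side is non--decreasing in $\ell$, so
\[
\Theta(\ell)^2\leq C\ell^2+C\ell\,\Theta(\ell),\qquad\text{and hence}\qquad\Theta(\ell)\leq C\ell .
\]
Therefore $\pay u\in L^2_\loc$. The bound depends only on $\chi$ and on local norms of $u$ and $\pax p$ in $L^\infty$ and of $v$ in $L^2$.

For a sequence $(u_k,v_k)$ as in the statement, this bound gives $\|u_k-u_k^\ell\|_{L^2}\leq C\ell$ locally, uniformly in $k$. For fixed $\ell$, the functions $u_k^\ell$ are locally bounded in $L^2_tH^1_{x,y}$ by \eqref{eq:der}, and $\pat u_k^\ell$ is locally bounded in $L^2_tH^{-1}_{x,y}$ by \eqref{eq:aver}. By the Aubin--Lions lemma $(u_k^\ell)_k$ is precompact in $L^2_\loc$, and consequently so is $(u_k)_k$. Hence $u_k$ converges strongly, which allows us to pass to the limit in $u_k^2$ and $u_kv_k$.

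\medskip
{\em Proof of (ii).} We may assume $\frac1q+\frac1r=1$, so that $1\leq r\leq2$. Translations are continuous in $L^r$. Therefore, as $\ell\to0$,
\[
\|R\|_{L^q}\leq C\ell,\qquad\|\pax u^\ell\|_{L^r}=\frac{\|\delta_\ell v\|_{L^r}}\ell=o(\ell^{-1}),\qquad\|S\|_{L^r}\to0,\qquad\|\pay u^\ell\|_{L^q}\leq C .
\]
The third relation holds because both $(uv)^\ell$ and $u^\ell v^\ell$ tend to $uv$ in $L^r$. By H\"older's inequality the last integral in \eqref{eq:ident} tends to zero. In the other terms we use that $u^\ell\to u$ boundedly almost everywhere, $v^\ell\to v$ in $L^1$ and $\pay u^\ell\to\pay u$ in $L^2$. The limit of \eqref{eq:ident} is \eqref{eq:renorm}, and Theorem \ref{t:rigid} is proved.

\section{Proof of Theorem \ref{t:cauchy}}\label{s:cauchy}

We construct one admissible subsolution which starts from $u_0$ and has a non--empty active set. It suffices to define $\ou$, since $\ov$ and $\oF$ will again be given by \eqref{eq:vF}. In case (H) we take $p=0$.

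\medskip
{\em Step 1: a short initial interval.} If $u_0\equiv0$, we put $t_1=0$ and $\ou(0)=0$ and go to Step 2. Assume now that $u_0\not\equiv0$.

In case (P) let $\cV=C_c^\infty(\Omega;\R^m)$, which is dense in $X$. In case (H) let $\cV$ consist of those elements of $C_c^\infty(\Omega;\R^m)$ which satisfy \eqref{eq:constr}. This space is dense in the subspace of $X$ defined by \eqref{eq:constr}. Indeed, fix $\vartheta\in C_c^\infty(0,1)$ with integral one and split a field $h$ into $\vartheta\int_0^1h\dd y$ and a remainder with zero mean in $y$. Mollify the first part in $x$. Approximate the second by test functions, and subtract $\vartheta$ times their means.

Let $\theta(y)$ be a smooth function which vanishes near $0$ and equals $1$ for $y\geq1$. Put $a_*=u_0-\theta U(0)\in X$. By density we can choose $d,a_j\in\cV$ with
\[
\int_\Omega u_0\cdot d\dd x\dd y=-1,\qquad\|a_j-a_*\|_X\leq4^{-j}\quad(j\geq0).
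\]
Let $(\chi_j)_{j\geq0}$ be a smooth partition of unity on $(0,1]$ with $\supp\chi_j\subset[2^{-j-1},2^{-j+1}]$ and $|\chi_j'|\leq C2^j$. Define
\[
a(\sigma)=\sigma d+\sum_j\chi_j(\sigma)a_j\in\cV,\qquad0<\sigma\leq1 .
\]
Since $a'(\sigma)-d=\sum_j\chi_j'(\sigma)(a_j-a_*)$, we have $a(\sigma)\to a_*$ and $a'(\sigma)\to d$ in $X$ as $\sigma\to0$.

We run through this path very quickly. Choose a smooth function $\Lambda$ on $(0,1]$ with
\begin{equation}\label{eq:Lambda}
\sigma\Lambda(\sigma)\geq1+\|a(\sigma)\|_{C^2}^2+\|\pay a(\sigma)\|_{L^2}^2 .
\end{equation}
For small $t$ define $\sigma(t)$ by $t=\int_0^{\sigma(t)}\Lambda^{-1}$, so that $\dot\sigma=\Lambda(\sigma)$, and put
\[
\ou(t)=\theta\,U(t)+a(\sigma(t)).
\]
This function is smooth for $t>0$ and vanishes on $\partial\Omega$, and $\ou(t)-U(t)\to u_0-U(0)$ in $X$ as $t\to0$. The function $\Lambda(\sigma(t))=\dot\sigma(t)$ is integrable at $t=0$. By \eqref{eq:Lambda} it follows that $\pay\ou$ is square integrable up to $t=0$. Also by \eqref{eq:Lambda}, on each bounded part $\Omega'$ of $\Omega$ we have
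\[
\|\ou(t)\|_{L^2(\Omega')}\leq C,\qquad\|\ov(t)\|_{L^2(\Omega')}+\|\oF(t)\|_{L^2(\Omega')}\leq C\Lambda(\sigma(t)).
\]
Hence $(1+|\ou|)(|\ov|+|\oF|)$ is locally integrable up to $t=0$. Differentiating \eqref{eq:H} and using \eqref{eq:Lambda} once more, we find
\[
\frac{\rm d}{{\rm d}t}\cH[\ou]=\Lambda(\sigma)\int_\Omega\ou\cdot a'(\sigma)\dd x\dd y+O\big(1+\|\pay a(\sigma)\|^2_{L^2}\big)=\Lambda(\sigma)\big(-1+o(1)\big)\qquad\text{as }t\to0 .
\]
We fix $t_1>0$ so small that this derivative is negative on $(0,t_1]$ and $\ou(t_1)\not\equiv0$.

\medskip
{\em Step 2: the interval $(t_1,\infty)$.} In case (H) we have $u_0\not\equiv0$ by assumption. We put
\[
\ou(t)={\rm e}^{-\lambda(t-t_1)}\,\ou(t_1),\qquad\text{where }\lambda\|\ou(t_1)\|_{L^2}^2>\|\pay\ou(t_1)\|^2_{L^2}.
\]
Then $\cH[\ou]$ has a negative derivative for $t>t_1$, and we obtain an admissible subsolution with active set $J=(0,t_1)\cup(t_1,\infty)$.

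In case (P) we introduce the antisymmetric matrix $W_{ij}=\partial_{x_i}U_j-\partial_{x_j}U_i$, which vanishes if $m=1$. The equation for the outer flow becomes $\pat U+b=WU$. For $t>t_1$ we put $\ou=U+z$, where
\[
\pat z=2\pay^2z+Wz,\qquad z|_{y=0}=-U,\qquad z(t_1)=\ou(t_1)-U(t_1).
\]
Let $\mathcal O(t,x)$ be the orthogonal matrix solving $\pat\mathcal O=W\mathcal O$ with $\mathcal O(t_1)={\rm Id}$. Then $\mathcal O^Tz$ solves the heat equation on the half--line, with $x$ as a parameter. Its initial value is smooth, vanishes for large $y$ and agrees with the smooth boundary value at the corner. The explicit solution formula shows that $z$ is smooth on $(t_1,\infty)\times\oO$ and that all its derivatives decay exponentially in $y$. It also shows that $z$, $\Grad z$ and $\pay z$ are continuous up to $t=t_1$ and bounded by $C_T{\rm e}^{-y}$ for $t_1\leq t\leq T$. We have
\begin{equation}\label{eq:heat}
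\pat\ou=2\pay^2\ou+W\ou-b,\qquad\ou|_{y=0}=0 .
\end{equation}
Inserting \eqref{eq:heat} into \eqref{eq:vF} and integrating the term $\pay^2\ou$, we see that $\ov$ and $\oF$ are locally bounded on $[t_1,\infty)\times\oO$. Since $W$ is antisymmetric and $U\cdot\pat U=-U\cdot b$, equation \eqref{eq:heat} also yields
\[
\frac{\rm d}{{\rm d}t}\cH[\ou]=-\|\pay\ou(t)\|_{L^2}^2\qquad\text{for }t>t_1 .
\]
We take the open set $J=(0,t_1)\cup\{t>t_1:\pay\ou(t)\not\equiv0\}$. If $t>t_1$ does not belong to $J$, then $\ou(t)\equiv0$ and therefore $U(t)\equiv0$. At such a time \eqref{eq:heat} reads $\pat\ou=-\Grad p$, so $\oF(t)=0$. This argument also shows that $J$ can be empty only if $u_0\equiv0$ and $U\equiv0$, which we have excluded. We have again obtained an admissible subsolution.

In both cases $\ou$ is continuous across $t=t_1$, so no additional term arises there in condition (iii) of Definition \ref{d:subs}.

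\medskip
{\em Step 3: conclusion.} Proposition \ref{p:subs} gives an admissible solution with initial datum $u_0$. It has the stated regularity because $\ou$ has it. To find infinitely many, take $\Psi\in C_c^\infty(J\times\Omega;\R^m)$ with $\pay\Psi\not\equiv0$. For all small $|\tau|$ the function $\ou+\tau\pay\Psi$ also defines, through \eqref{eq:vF}, an admissible subsolution with the same active set, initial datum and regularity. By Proposition \ref{p:subs}, each of these infinitely many functions is a uniform limit of admissible solutions with initial datum $u_0$ and with the stated regularity. The set of such solutions therefore cannot be finite, and Theorem \ref{t:cauchy} is proved.

\section{Optimality of the exponents}\label{s:sharp}

We now compare Theorems \ref{t:flex} and \ref{t:rigid}. The first one already fails to improve in the simplest situation, that of a constant outer flow.

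\begin{theorem}\label{t:sharp}
Let $m=1$, let $U$ be constant and $\pax p=0$. Then Theorem \ref{t:flex} becomes false if one of the following requirements, understood in $(0,\infty)\times\Omega$, is added to its conclusion:
\[
\pay u\in L^\infty_\loc,\qquad\text{or}\qquad v\in L^r_\loc\ \text{ for some }r>1 .
\]
\end{theorem}

\begin{proof}
Choose a profile with $\sup|\ou|>B+3$, where $B=\sup|\ou(0)|\geq|U|$. Suppose that $(u,v)$ is a solution as in Theorem \ref{t:flex} with $\ep=1$ which meets one of the two requirements. In view of \eqref{eq:class}, Theorem \ref{t:rigid} (ii) applies in either case.

Take the convex function $\eta(u)=(|u|-B-2)_+^3$. Since $|u-\ou|\leq1$, on every bounded time interval $\eta(u)$ vanishes near $t=0$, near $\partial\Omega$ and for large $y$. We can therefore integrate \eqref{eq:renorm} over $\Omega$, and we find that $\int_\Omega\eta(u)\dd x\dd y$ is non--increasing. Hence it vanishes, and $|u|\leq B+2$. This contradicts $\sup|\ou|>B+3$.
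\end{proof}

Next we return to the theorem of Luo and Xin \cite{LX} quoted in the Introduction. Let $m=1$ and perturb a classical solution by $(\pay\Psi,-\pax\Psi)$, where $\Psi=\zeta(t,y)\sin(2\pi x)\sin(\lambda t)$ and $\zeta\not\equiv0$ is a test function. The perturbation is smooth, compactly supported, divergence--free and has zero mean in $x$. For large $\lambda$ the perturbed pair is not a solution, since the time derivative is the only term in the equation which grows with $\lambda$. By Theorem \ref{t:rigid} (i), it is then not a weak-$*$ limit in $L^\infty$ of weak solutions. So the restriction to three space dimensions in \cite{LX} is necessary.

Theorem \ref{t:flex} also has a consequence for the wall shear stress. For solutions satisfying \eqref{eq:class} the trace $\pay u|_{y=0}$ is well defined. For the solutions we construct it equals $\pay\ou|_{y=0}$, because $u-\ou$ is a limit of compactly supported functions in the norm $\|\cdot\|_{(2)}$. Within the class \eqref{eq:class}, the wall shear stress can thus be prescribed to be that of an arbitrary profile with the given initial value. None of this contradicts uniqueness among monotone solutions, since the construction gives no pointwise control of $\pay u$.

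Some questions are not settled here. We do not claim that the solutions of Theorem \ref{t:cauchy} satisfy a local energy inequality, or that they arise as limits of Navier--Stokes flows. Theorem \ref{t:rigid} is proved only for $m=1$. Finally, for bounded two--dimensional solutions with $v\in L^r_\loc$, $1<r<2$, we have established \eqref{eq:renorm} only when $\pay u$ lies in the dual Lebesgue space, and we do not know whether this assumption can be dropped.

\end{document}
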